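\documentclass[a4paper]{article}
\usepackage{a4,amssymb,amsmath,amsthm,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{openprob}[thm]{Open problem}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Om}{\Omega}
\newcommand{\clOm}{\overline{\Omega}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\setm}{\setminus}
\newcommand{\Wp}{W^{1,p}}
\newcommand{\Wploc}{W^{1,p}_{\rm loc}}
\newcommand{\A}{\mathcal{A}}
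\newcommand{\LL}{\mathcal{L}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\imp}{$\Rightarrow$}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Removable sets for continuous Sobolev functions\\
and curves with countably many crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
We show that a closed set $E\subset\R^n$ is removable for continuous
$\Wp$ functions, $1<p<\infty$, if and only if the $p$-modulus of condensers
is unchanged when one only keeps the curves meeting $E$ in countable sets.
For $p=n$, the removable sets are thus exactly the closed CNED sets, which
proves the Sobolev version of a conjecture by Ntalampekos.
In the plane, we show that the compact CNED sets are also exactly the sets
removable for continuous holomorphic functions with finite Dirichlet integral.
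The proof treats the complement of $E$ as a noncomplete metric space.
It also identifies the closure of $C(\clOm)\cap\Wp(\Om)$ in $\Wp(\Om)$ for
every bounded open set $\Om$.

\bigskip
\noindent
\emph{Key words and phrases}:
CNED set,
completion,
condenser capacity,
continuous analytic capacity,
discrete convolution,
modulus of curve families,
noncomplete metric space,
Poincar\'e inequality,
removable set,
Sobolev space,
upper gradient.
}

\section{Introduction}

The purpose of this paper is to characterize the closed sets which are
removable for continuous Sobolev functions.
We do this by regarding the complement of such a set as a noncomplete
metric space, and working in a suitable complete space containing it.

Let $n\ge2$ and $1<p<\infty$.
If $F_0$ and $F_1$ are disjoint compact subsets of an open set
$G\subset\R^n$, then $\Ga(F_0,F_1;G)$ is the family of rectifiable curves in
$G$ joining $F_0$ to $F_1$.
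For $E\subset\R^n$, we let $\Ga_E$ consist of the rectifiable curves whose
traces meet $E$ in at most countably many points.
The second part of the following definition is due to
Ntalampekos~\cite{NtMetric}.

\begin{deff}
A closed set $E\subset\R^n$ is \emph{$p$-removable} if every continuous
function $u:\R^n\to\R$ with $u\in\Wp(\R^n\setm E)$ belongs to $\Wp(\R^n)$.

It is \emph{CNED} (countably negligible for extremal distances) if
\[
   \Mod_n(\Ga(F_0,F_1;\R^n)\cap\Ga_E)=\Mod_n\Ga(F_0,F_1;\R^n)
\]
for all disjoint continua $F_0,F_1\subset\R^n$.
\end{deff}

If continuity is not required of $u$, then removability is well understood.
By results of Ahlfors--Beurling~\cite{AB}, Hedberg~\cite{Hedberg} and
Vodop'yanov--Gol'dshtein~\cite{VG}, a set is removable in this stronger sense
exactly when deleting it does not affect the capacities of condensers.
For $p=n$ these are the classical NED sets.
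Koskela~\cite{Koskela} showed that, for sets of measure zero, this is also
equivalent to a $p$-Poincar\'e inequality on $\R^n\setm E$.

For continuous functions there are many more removable sets, such as
hyperplanes and quasicircles.
Geometric sufficient conditions were given by Jones~\cite{Jones} and
Jones--Smirnov~\cite{JS}, who were motivated by the fact that $n$-removable
sets are removable for quasiconformal homeomorphisms.
Ntalampekos~\cite{NtMetric}, \cite{NtCNED} proved that closed CNED sets are
removable in both of these senses.
He verified the CNED condition for sets of $\sigma$-finite
$(n-1)$-dimensional measure and for the boundaries satisfying the
quasihyperbolic condition in~\cite{JS}, and conjectured that it is also
necessary for quasiconformal removability.
The conjecture is the conjunction of two statements: that $n$-removable sets
are CNED, and that quasiconformally removable sets are $n$-removable.
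As far as we know, both have been open, also in the plane.
Our main result settles the first one.
(Theorem~\ref{thm-main} covers all $1<p<\infty$ and contains several further
characterizations.)

\begin{thm}\label{thm-CNED}
A closed set $E\subset\R^n$ is $n$-removable if and only if it is CNED.
\end{thm}

Results proved under the CNED condition thus become available for all
$n$-removable sets.
For instance, it follows from Ntalampekos~\cite{NtRigid} that circle domains
with $2$-removable boundaries are conformally rigid.

We do not settle the second statement.
In the plane, however, we can replace Sobolev functions by holomorphic ones.
This gives the following continuous counterpart of the Ahlfors--Beurling
characterization of NED sets.

\begin{thm}\label{thm-hol}
A compact set $E\subset\C$ is CNED if and only if every continuous function
$F:\C\cup\{\infty\}\to\C$, which is holomorphic outside $E$ and satisfies
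$\int_{\C\setm E}|F'|^2\,dA<\infty$, is constant.

In particular, compact sets of zero continuous analytic capacity are CNED
and $2$-removable.
\end{thm}

Our approach has similarities with Bj\"orn--Bj\"orn~\cite{BB}, where Sobolev
functions on a noncomplete space are studied by extending them to its
completion, and where discrete convolutions are used to turn a Poincar\'e
inequality into such an extension.
The latter argument applies here almost unchanged, and gives the sufficiency
of our conditions involving Poincar\'e inequalities.
For the necessity, we need completeness with respect to a metric which
depends on the gradient.
The inner metric on $\R^n\setm E$ given by a weight $g$ is usually
noncomplete.
It becomes a complete metric on the whole space if all curves in $\Ga_E$ are
allowed, because adding an end point does not destroy countability.
In Section~\ref{sect-complete} we show that this completeness makes a certain
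space of functionals weak$^*$ sequentially closed.
The Krein--\v{S}mulian theorem then leads to continuous approximations,
without any need to construct curves.

The same argument shows which Sobolev functions on a bounded open set $\Om$
are limits of functions extending continuously to the completion $\clOm$.
No regularity of $\partial\Om$ is needed, and it may have positive measure.

\begin{thm}\label{thm-closure}
Let $\Om\subset\R^n$ be bounded and open, and let $u\in\Wp(\Om)$.
Then $u$ belongs to the closure of $C(\clOm)\cap\Wp(\Om)$ in $\Wp(\Om)$ if and
only if there are $\hat u:\clOm\to\R$, with $\hat u=u$ a.e.\ in $\Om$, and a
Borel function $g:\clOm\to[0,\infty]$, with $g\in L^p(\Om)$, such that
\[
   |\hat u(x)-\hat u(y)|\le\int_\ga g\,ds
\]
whenever $\ga\in\Ga_{\partial\Om}$ is a curve in $\clOm$ from $x$ to $y$.
\end{thm}

Theorem~\ref{thm-closure} is proved in Section~\ref{sect-approx}, together
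with an equality between modulus and capacity.
Removable sets are treated in Section~\ref{sect-rem}, and holomorphic
functions in Section~\ref{sect-hol}.

\section{Upper gradients and tame curves}

All curves are compact and rectifiable, and constant curves are allowed.
The trace of $\ga$ is denoted by $|\ga|$, while $|A|$ is the Lebesgue measure
of a set $A$.
Finite sets are regarded as countable.
Balls $B=B(x,r)$ are open, $\la B=B(x,\la r)$ and $u_B=\fint_B u\,dx$.

A Borel function $\rho\ge0$ is \emph{admissible} for a curve family $\Ga$ if
$\int_\ga\rho\,ds\ge1$ for all $\ga\in\Ga$.
The \emph{$p$-modulus} $\Mod_p\Ga$ is the infimum of $\int_{\R^n}\rho^p\,dx$
over all admissible $\rho$.
A Borel function $g\ge0$ is an \emph{upper gradient} of a real-valued
function $u$ in an open set $\Om$ if
\begin{equation}\label{eq-ug}
   |u(x)-u(y)|\le\int_\ga g\,ds
\end{equation}
for every curve $\ga$ in $\Om$, where $x$ and $y$ are its end points.
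We use the following standard facts, see
Heinonen--Koskela--Shanmugalingam--Tyson~\cite[Chapters~5--7]{HKST}.
\begin{itemize}
\item[(F1)]
If $\Ga_1\subset\Ga_2\subset\cdots$, then
$\Mod_p\bigcup_j\Ga_j=\lim_{j\to\infty}\Mod_p\Ga_j$.
\item[(F2)]
If $u\in L^p(\Om)$ has an upper gradient $g\in L^p(\Om)$, then $u\in\Wp(\Om)$
and $|\nabla u|\le g$ a.e.
\item[(F3)]
If $u\in\Wploc(\Om)$ is continuous, $\nabla u\in L^p(\Om)$ and $\eps>0$, then
$u$ has an upper gradient $g$ in $\Om$ with
$\|g\|_{L^p(\Om)}\le\|\nabla u\|_{L^p(\Om)}+\eps$.
\end{itemize}
Let $M$ be the centred Hardy--Littlewood maximal operator, and let $[x,z]$ be
the segment from $x$ to $z$.
For Borel functions $\rho\ge0$, Fubini's theorem gives
\begin{equation}\label{eq-segments}
   \fint_{B(x,r)}\int_{[x,z]}\rho\,ds\,dz
   \le r\int_0^1\fint_{B(x,tr)}\rho\,dy\,dt\le rM\rho(x).
\end{equation}

\begin{deff}
Let $\Om\subset K\subset\R^n$, where $\Om$ is open.
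A curve $\ga$ in $K$ is \emph{tame} if $|\ga|\setm\Om$ is countable.
A Borel function $g:K\to[0,\infty]$ is a \emph{tame upper gradient} of
$u:K\to\R$ if \eqref{eq-ug} holds for all tame curves.
\end{deff}

Continuous functions cannot gain any variation on countable sets.
The following lemma is a well-known consequence of this.

\begin{lem}\label{lem-cont}
Let $u:K\to\R$ be continuous, with $u\in\Wploc(\Om)$ and
$\nabla u\in L^p(\Om)$, and let $\eps>0$.
Then $u$ has a tame upper gradient $g$ which vanishes outside $\Om$ and
satisfies $\|g\|_{L^p(\Om)}\le\|\nabla u\|_{L^p(\Om)}+\eps$.

Consequently, if $\Ga$ is a family of tame curves, and the values of $u$ at
the two end points of each $\ga\in\Ga$ differ by at least $t>0$, then
\begin{equation}\label{eq-mod-upper}
   \Mod_p\Ga\le t^{-p}\int_\Om|\nabla u|^p\,dx.
\end{equation}
\end{lem}

\begin{proof}
Take $g$ from (F3) and extend it by zero.
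Let $\ga$ be a tame curve parameterized by arc length.
Then $\ga^{-1}(\Om)$ is a countable union of disjoint intervals $I_j$, and
$u(\ga(I_j))$ is an interval of length at most $\int_{I_j}g(\ga(s))\,ds$.
These intervals cover all but countably many points of the interval
$u(|\ga|)$, which proves \eqref{eq-ug}.
For the last part, note that $g/t$ is admissible for $\Ga$ and let
$\eps\to0$.
\end{proof}

\section{Completeness and weak$^*$ limits}\label{sect-complete}

\emph{In this section and the next, $\Om\subset\R^n$ is bounded and open, and
$K\supset\Om$ is compact.}

\medskip

We write
\[
   \A=\{v\in C(K): v|_\Om\in\Wp(\Om)\}.
\]
Fix a Borel function $g:K\to[1,\infty]$ with $g\in L^p(\Om)$, and let
\[
   D(x,y)=\min\biggl\{1,\inf_\ga\int_\ga g\,ds\biggr\},\quad x,y\in K,
\]
where the infimum is taken over all tame curves from $x$ to $y$, and
$\inf\varnothing=\infty$.
This is a metric with $D(x,y)\ge\min\{1,|x-y|\}$.
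Topological notions refer to the Euclidean metric, unless they have the
prefix $D$.
Note that a $D$-compact set is compact, and that the two topologies agree
on it.

Let $\LL$ be the space of real-valued $D$-Lipschitz functions on $K$, with
the norm
\[
   \|\phi\|_\LL=\sup_K|\phi|+\Lip_D\phi.
\]
It is a lattice and an algebra, and it contains the Euclidean Lipschitz
functions on $K$.
Functions in $\LL$ are bounded, but need not be continuous.
They can, however, be integrated against the following measures.

\begin{deff}
A finite signed Borel measure $\nu$ on $K$ is \emph{$D$-tight} if for every
$\eps>0$ there is a $D$-compact set $A$ with $|\nu|(K\setm A)\le\eps$.
\end{deff}

Indeed, each $\phi\in\LL$ is continuous on such sets $A$, and is thus
$|\nu|$-measurable.
The $D$-tight measures form a vector space, and we regard them as elements
of $\LL^*$.

\begin{lem}\label{lem-D}
The following are true.
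\begin{enumerate}
\item\label{D-complete}
The metric space $(K,D)$ is complete.
\item\label{D-tight}
The Lebesgue measure restricted to $\Om$ is $D$-tight.
\item\label{D-embed}
There is a constant $C_g$ such that
$\|\phi\|_{\Wp(\Om)}\le C_g\|\phi\|_\LL$ for all $\phi\in\LL$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{D-complete}
It is enough to consider sequences with $D(x_j,x_{j+1})<2^{-j}$, $j\ge1$.
Join $x_j$ to $x_{j+1}$ by a tame curve $\ga_j$ with
$\int_{\ga_j}g\,ds<2^{-j}$.
As $g\ge1$, the concatenation of $\ga_j,\ga_{j+1},\ldots$ has finite length
and converges to a point $x\in K$, which is independent of $j$.
Adding $x$ to it, we get a curve which still has only countably many points
outside $\Om$.
Hence $D(x_j,x)\le2^{1-j}$.

\ref{D-tight}
The compact sets
\[
   A_k=\{x\in\Om: M(g\chi_\Om)(x)\le k \text{ and }
          \dist(x,\R^n\setm\Om)\ge1/k\}
\]
increase and cover almost all of $\Om$.
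Let $x,y\in A_k$ with $0<r:=|x-y|<1/(2k)$.
If $z\in B(x,r)$, then $[x,z]\cup[z,y]$ is a curve in $\Om$.
Averaging over $z\in B(x,r)\subset B(y,2r)$ and using \eqref{eq-segments}
shows that $D(x,y)\le2^{n+2}kr$.
Thus $A_k$ is $D$-compact.

\ref{D-embed}
By \ref{D-tight}, $\phi$ is measurable in $\Om$.
If $\Lip_D\phi\le1$, then $g$ is an upper gradient of $\phi$ in $\Om$, and
(F2) applies.
\end{proof}

The next lemma is where the completeness is used.
It is a variant of a theorem by Pachl~\cite{Pachl} on measures on complete
metric spaces, and we give a direct proof.

\begin{lem}\label{lem-tight}
Let $\nu_j$ be $D$-tight measures which converge weak$^*$ in $C(K)^*$ to
$\nu$, and which form a Cauchy sequence in $\LL^*$.
Then $\nu$ is $D$-tight and $\int\phi\,d\nu_j\to\int\phi\,d\nu$ for every
$\phi\in\LL$.
\end{lem}

\begin{proof}
By the uniform boundedness principle, $N:=\sup_j|\nu_j|(K)<\infty$.
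Let $\La$ be the limit of $\nu_j$ in $\LL^*$.
Then
\[
   \kappa:=\sup\{\La\phi:\phi\in\LL \text{ and } |\phi|\le1\}\le N,
\]
and $\La\phi=\int\phi\,d\nu$ when $\phi$ is Lipschitz in the Euclidean sense.
We write $\phi^{(t)}=\max\{-t,\min\{\phi,t\}\}$, and interpret suprema over
the empty set as $0$.

\emph{Step\/ \textup{1}. For all $\de,\eps>0$ there is a finite nonempty set
$S\subset K$ such that $\psi=\min\{1,\dist_D(\,\cdot\,,S)/\de\}$ satisfies}
\begin{equation}\label{eq-step1}
   |\La\phi|\le\eps\quad\text{whenever } \phi\in\LL
   \text{ and } |\phi|\le\psi.
\end{equation}
Choose $\phi_0\in\LL$ with $|\phi_0|\le1$ and $\La\phi_0>\kappa-\eps/3$.
Regardless of $S$, we have
$\|\phi_0\psi\|_\LL\le L:=(1+1/\de)\|\phi_0\|_\LL$.
Fix $j$ such that $L\|\La-\nu_j\|_{\LL^*}<\eps/3$.
Since $\nu_j$ is $D$-tight, we can make $\int\psi\,d|\nu_j|<\eps/3$ by letting
$S$ be a sufficiently fine net in a suitable $D$-compact set.
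Then $|\La(\phi_0\psi)|<2\eps/3$.
If $|\phi|\le\psi$, then $|\phi_0(1-\psi)\pm\phi|\le1$ and so
\[
   \kappa\ge\La\phi_0-\La(\phi_0\psi)+|\La\phi|\ge\kappa-\eps+|\La\phi|,
\]
which proves \eqref{eq-step1}.

\emph{Step\/ \textup{2}. For every $\eps>0$ there is a $D$-compact set $A$
such that}
\begin{equation}\label{eq-step2}
   |\La\phi|\le N\sup_A|\phi|+\eps\sup_K|\phi|
   \quad\text{for all }\phi\in\LL.
\end{equation}
Let $S_k$ and $\psi_k$ be given by Step~1, with $1/k$ and $2^{-k}\eps$ in
place of $\de$ and $\eps$.
Put
\[
   A_m=\{x\in K:\dist_D(x,S_k)\le1/k\text{ for }k=1,\ldots,m\}
   \quad\text{and}\quad A=\bigcap_{m=1}^\infty A_m.
\]
The sets $A_m$ are $D$-closed and decreasing.
Every sequence with $x_m\in A_m$ is totally bounded with respect to $D$.
By Lemma~\ref{lem-D}\,\ref{D-complete}, it thus has a subsequence which
$D$-converges to a point in $A$.
It follows that $A$ is $D$-compact, and that
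$\sup_{A_m}|\phi|\to\sup_A|\phi|$ for all $\phi\in\LL$.

Let $\phi\in\LL$ with $|\phi|\le1$, and put $t=\sup_{A_m}|\phi|$.
The function $\phi-\phi^{(t)}$ vanishes on $A_m$, and at each point outside
$A_m$ one of $\psi_1,\ldots,\psi_m$ equals $1$.
Hence $|\phi-\phi^{(t)}|\le\psi_1+\cdots+\psi_m$.
Truncating successively at $\pm\psi_1,\ldots,\pm\psi_m$, we can write
$\phi-\phi^{(t)}=\phi_1+\cdots+\phi_m$ with $\phi_k\in\LL$ and
$|\phi_k|\le\psi_k$.
Therefore $|\La\phi|\le Nt+\eps$, and letting $m\to\infty$ gives
\eqref{eq-step2}.

\emph{Step\/ \textup{3}. Conclusion.}
Applying \eqref{eq-step2} to Euclidean Lipschitz functions vanishing on the
compact set $A$ shows that $|\nu|(K\setm A)\le\eps$.
Thus $\nu$ is $D$-tight.
Finally, let $\phi\in\LL$ with $|\phi|\le1$.
As $\phi|_A$ is continuous, there is a Euclidean Lipschitz function $\phi'$
such that $|\phi'|\le1$ on $K$ and $|\phi-\phi'|\le\eps$ on $A$.
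Since $\La\phi'=\int\phi'\,d\nu$, we get
\[
   \biggl|\La\phi-\int\phi\,d\nu\biggr|
   \le|\La(\phi-\phi')|+\int|\phi-\phi'|\,d|\nu|\le2(N+2)\eps.
\]
As $\eps>0$ was arbitrary, $\La\phi=\int\phi\,d\nu$.
\end{proof}

We can now transfer linear identities from $\A$ to $\LL$.
For this we need the following consequence of the Krein--\v{S}mulian theorem:
a convex set in the dual of a separable Banach space is weak$^*$ closed if it
is weak$^*$ sequentially closed, see Conway~\cite[Section~V.12]{Conway}.

\begin{prop}\label{prop-key}
Let $\nu$ be a finite signed Borel measure on $K$ and $T\in\Wp(\Om)^*$.
Assume that $\int v\,d\nu=T(v)$ for all $v\in\A$.
Then $\nu$ is $D$-tight and
\begin{equation}\label{eq-identity}
   \int\phi\,d\nu=T(\phi)\quad\text{for all }\phi\in\LL.
\end{equation}
\end{prop}

\begin{proof}
We identify the dual of the separable Banach space $Y=C(K)\times\Wp(\Om)$
with the space of pairs $(\nu,T)$, acting by
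\[
   (v,w)\longmapsto\int v\,d\nu-T(w).
\]
Let $Z\subset Y^*$ be the linear subspace of all pairs for which $\nu$ is
$D$-tight and \eqref{eq-identity} holds.

We first show that $Z$ is weak$^*$ closed.
Assume that $(\nu_j,T_j)\in Z$ converge weak$^*$ to $(\nu',T')$.
As $\Wp(\Om)$ is reflexive, $T_j\to T'$ weakly in $\Wp(\Om)^*$.
By Mazur's lemma, we may replace $(\nu_j,T_j)$ by a convex combination of the
pairs $(\nu_i,T_i)$, $i\ge j$, so that $T_j\to T'$ in norm.
The new pairs belong to $Z$ and have the same weak$^*$ limit.
By \eqref{eq-identity} and Lemma~\ref{lem-D}\,\ref{D-embed},
\[
   \|\nu_i-\nu_j\|_{\LL^*}\le C_g\|T_i-T_j\|_{\Wp(\Om)^*}\to0,
   \quad\text{as }i,j\to\infty.
\]
Lemma~\ref{lem-tight} now shows that $(\nu',T')\in Z$.
Hence $Z$ is weak$^*$ sequentially closed, and thus weak$^*$ closed.

For $f\in C_c(\Om)$, put $T_f(w)=\int_\Om fw\,dx$.
Then $(f\,dx,T_f)\in Z$, by Lemma~\ref{lem-D}\,\ref{D-tight}.
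So if $(v,w)\in Y$ is annihilated by $Z$, then $v=w$ a.e.\ in $\Om$, and in
particular $v\in\A$.
By assumption, the pair $(\nu,T)$ in the statement annihilates all such
$(v,w)$.
The bipolar theorem therefore implies that $(\nu,T)\in Z$.
\end{proof}

\section{Approximation by continuous functions}\label{sect-approx}

In the following result, the prescribed values are allowed to be taken on
$K\setm\Om$.
This will be important, as the continua in the CNED condition may meet $E$.

\begin{thm}\label{thm-approx}
Assume that $u:K\to[0,1]$ has a tame upper gradient $\rho\in L^p(\Om)$.
Let $F_0,F_1\subset K$ be disjoint compact sets, possibly empty, such that
$u=0$ on $F_0$ and $u=1$ on $F_1$.

Then $u\in\Wp(\Om)$, $|\nabla u|\le\rho$ a.e.\ in $\Om$, and there are
$v_j\in\A$ such that $v_j=0$ on $F_0$, $v_j=1$ on $F_1$ and $v_j\to u$ in
$\Wp(\Om)$.
\end{thm}

When $\rho$ is an upper gradient along \emph{all} curves in a complete space,
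approximation by continuous functions has been obtained by a different method
in Eriksson-Bique--Poggi-Corradini~\cite{EBPC}.
Here nothing is assumed along curves which leave $\Om$ uncountably often.

\begin{proof}
We use Section~\ref{sect-complete} with $g=\rho+1$.
Then $u\in\LL$, so $u\in\Wp(\Om)$, and $|\nabla u|\le\rho$ a.e.\ by (F2).
Let $F=F_0\cup F_1$ and
\[
   \mathcal K=\{v\in\A: v\le0\text{ on }F_0\text{ and }v\ge1\text{ on }F_1\}.
\]
Truncation at the levels $0$ and $1$ is continuous on $\Wp(\Om)$ and leaves
$u$ unchanged.
It is thus enough to show that $u$ lies in the closure of the convex set
$\mathcal K$ in $\Wp(\Om)$.
If not, then there are $T\in\Wp(\Om)^*$ and $c\in\R$ such that
\[
   T(u)<c\le T(v)\quad\text{for all }v\in\mathcal K.
\]
Fix a Euclidean Lipschitz function $v_0$ with $v_0=u$ on $F$.
If $w\in\A$ satisfies $w\le0$ on $F_0$ and $w\ge0$ on $F_1$, then
$v_0+tw\in\mathcal K$ for all $t>0$, and hence $T(w)\ge0$.
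For $v\in\A$, we apply this to $w=(2v_0-1)\sup_F|v|\pm v$ and obtain
\[
   |T(v)|\le T(2v_0-1)\sup_F|v|.
\]
By the Hahn--Banach and Riesz representation theorems, there is thus a signed
measure $\nu$ carried by $F$ such that $T(v)=\int v\,d\nu$ for all $v\in\A$.
But then Proposition~\ref{prop-key} yields the contradiction
\[
   T(u)=\int u\,d\nu=\int v_0\,d\nu=T(v_0)\ge c.\qedhere
\]
\end{proof}

As a consequence, we get a counterpart for tame curves of the equality between
modulus and capacity due to Ziemer~\cite{Ziemer} and Hesse~\cite{Hesse}.

\begin{cor}\label{cor-mod-cap}
Let $F_0,F_1\subset K$ be disjoint compact sets, and let $\Ga$ be the family
of tame curves joining $F_0$ to $F_1$.
Then
\[
   \Mod_p\Ga=\inf\biggl\{\int_\Om|\nabla v|^p\,dx:
      v\in\A,\ v=0\text{ on }F_0\text{ and }v=1\text{ on }F_1\biggr\}.
\]
\end{cor}

\begin{proof}
The inequality $\le$ follows from \eqref{eq-mod-upper}.
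Conversely, let $\rho\in L^p(\R^n)$ be admissible for $\Ga$, and put
\[
   u(x)=\min\biggl\{1,\inf_\ga\int_\ga\rho\,ds\biggr\},\quad x\in K,
\]
where the infimum is taken over all tame curves from $F_0$ to $x$.
Then $u=0$ on $F_0$ and $u=1$ on $F_1$.
Since tame curves can be reversed and concatenated, $\rho$ is a tame upper
gradient of $u$.
The functions $v_j$ provided by Theorem~\ref{thm-approx} satisfy
\[
   \lim_{j\to\infty}\int_\Om|\nabla v_j|^p\,dx
   =\int_\Om|\nabla u|^p\,dx\le\int_{\R^n}\rho^p\,dx.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-closure}]
Let $K=\clOm$.
If $\hat u$ and $g$ exist, then Theorem~\ref{thm-approx} with
$F_0=F_1=\varnothing$ applies, after rescaling, to the truncations of $\hat u$
at $\pm k$.
These belong therefore to the closure of $\A$, and they converge to $u$ in
$\Wp(\Om)$ as $k\to\infty$.

Conversely, assume that $v_j\in\A$ and $\|v_j-u\|_{\Wp(\Om)}\le2^{-j}$,
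$j\ge1$.
Then $v_j\to u$ a.e.\ in $\Om$.
Put $w_1=v_1$ and $w_j=v_j-v_{j-1}$ for $j\ge2$.
By Lemma~\ref{lem-cont}, $w_j$ has a tame upper gradient $g_j$ such that
$g:=\sum_jg_j\in L^p(\Om)$.
Let $\hat u=\lim_{j\to\infty}v_j$ where this limit exists in $\R$, and
$\hat u=0$ elsewhere.
If $\ga$ is a tame curve from $x$ to $y$, then
\[
   \sum_{j=1}^\infty|w_j(x)-w_j(y)|\le\int_\ga g\,ds.
\]
When the right-hand side is finite, the limit thus exists either at both or at
none of the points $x$ and $y$.
In both cases, $|\hat u(x)-\hat u(y)|\le\int_\ga g\,ds$.
\end{proof}

\section{Removable sets and Poincar\'e inequalities}\label{sect-rem}

\emph{From now on, $E\subset\R^n$ is closed and $X=\R^n\setm E$.}

\begin{thm}\label{thm-main}
Let $1<p<\infty$. Then the following are equivalent.
\begin{enumerate}
\item\label{m-rem}
$E$ is $p$-removable.
\item\label{m-mod}
For all open $G\subset\R^n$ and all disjoint compact sets $F_0,F_1\subset G$,
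\begin{equation}\label{eq-mod-equal}
   \Mod_p(\Ga(F_0,F_1;G)\cap\Ga_E)=\Mod_p\Ga(F_0,F_1;G).
\end{equation}
\item\label{m-comp}
There is $C_0$ such that for all balls $B$ and all disjoint compact sets
$F_0,F_1\subset B$,
\[
   \Mod_p\Ga(F_0,F_1;B)\le C_0\Mod_p(\Ga(F_0,F_1;B)\cap\Ga_E).
\]
\item\label{m-PI}
There are $C_1$ and $\la\ge1$ such that for all balls $B=B(x,r)$ and all
continuous $u:\R^n\to\R$ with $u\in\Wp(X)$,
\[
   \fint_B|u-u_B|\,dx\le C_1r
   \biggl(\frac1{|B|}\int_{\la B\cap X}|\nabla u|^p\,dx\biggr)^{1/p}.
\]
\item\label{m-ring}
The equality \eqref{eq-mod-equal} holds whenever $G=\R^n$,
$F_0=\overline{B(a,r)}$ and $F_1=\partial B(a,R)$, where $a\in\R^n$ and
$0<r<R$.
\end{enumerate}
\end{thm}

The main implication is \ref{m-rem} \imp\ \ref{m-mod}.
For $p=n$, conditions of the types \ref{m-mod} and \ref{m-comp} were shown to
be sufficient for removability in Ntalampekos~\cite{NtCNED}.
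The equivalence of \ref{m-rem} and \ref{m-PI} is the continuous version of the
result by Koskela~\cite{Koskela} mentioned in the introduction.
Our proof of \ref{m-ring} \imp\ \ref{m-rem} is a variational argument in the
spirit of Hedberg~\cite{Hedberg}.

One cannot replace ``countably many'' by ``finitely many'' in the definition
of $\Ga_E$, as the following example shows.

\begin{example}
Let $E=\bigl\{0,1,\tfrac12,\tfrac13,\ldots\bigr\}\times\R^{n-1}$.
The modulus in \ref{m-ring} is attained by the radial segments, and for almost
every direction these belong to $\Ga_E$.
So $E$ is $p$-removable for all $p$.
At the same time, every curve from $\{x:x_1<0\}$ to $\{x:x_1>0\}$ meets $E$ in
infinitely many points.
\end{example}

It is known that $p$-removable sets have measure zero, see
Ntalampekos~\cite{NtGasket}.
We need this in the following form.

\begin{lem}\label{lem-null}
Assume that for every ball $B$ there is $C_B$ such that
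\begin{equation}\label{eq-closed-graph}
   \|\nabla v\|_{L^p(\R^n)}\le C_B(\sup|v|+\|\nabla v\|_{L^p(X)})
   \quad\text{for all }v\in C_c^\infty(B).
\end{equation}
Then $|E|=0$.
The assumption is satisfied if $E$ is $p$-removable.
\end{lem}

\begin{proof}
Let $\eta\in C_c^\infty(B)$.
Apply \eqref{eq-closed-graph} to $\eps\eta\sin(x_1/\eps)$ and
$\eps\eta\cos(x_1/\eps)$, add the two inequalities and let $\eps\to0$.
This gives $\|\eta\|_{L^p(B)}\le2C_B\|\eta\|_{L^p(B\cap X)}$.
By density, the same is true for $\eta=\chi_{B\cap E}$, and so $|B\cap E|=0$.

The continuous functions on $\R^n$ which vanish outside $B$ and belong to
$\Wp(X)$ form a Banach space with the norm $\sup|v|+\|\nabla v\|_{L^p(X)}$.
If $E$ is $p$-removable, then this space is contained in $\Wp(\R^n)$, and
\eqref{eq-closed-graph} follows from the closed graph theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
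We let $C$ denote constants depending only on $n$, $p$ and the constants in
the assumption at hand.

\ref{m-rem} \imp\ \ref{m-mod}
By Lemma~\ref{lem-null}, $|E|=0$.
Let $G_1\subset G_2\subset\cdots$ be bounded open sets such that
$F_0\cup F_1\subset G_j$, $\overline G_j\subset G$ and $\bigcup_jG_j=G$.
Fix $j$, and let $K=\overline G_j$ and $\Om=G_j\setm E$.

Let $v\in\A$, with $v=0$ on $F_0$ and $v=1$ on $F_1$.
Applying \ref{m-rem} to $\eta v$, where $\eta\in C_c^\infty(G_j)$, shows that
$v\in\Wploc(G_j)$.
Hence, by (F3) and since $|E|=0$,
\[
   \Mod_p\Ga(F_0,F_1;G_j)\le\int_{G_j}|\nabla v|^p\,dx
   =\int_\Om|\nabla v|^p\,dx.
\]
Every tame curve lies in $G$ and belongs to $\Ga_E$.
Taking the infimum over $v$, we therefore conclude from
Corollary~\ref{cor-mod-cap} that
\[
   \Mod_p\Ga(F_0,F_1;G_j)\le\Mod_p(\Ga(F_0,F_1;G)\cap\Ga_E).
\]
By (F1), the left-hand side tends to $\Mod_p\Ga(F_0,F_1;G)$ as $j\to\infty$.
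The reverse inequality in \eqref{eq-mod-equal} is trivial.

\ref{m-mod} \imp\ \ref{m-comp} and \ref{m-mod} \imp\ \ref{m-ring}
These are immediate.

\ref{m-comp} \imp\ \ref{m-PI}
Let $m$ be a median of $u$ in $B$, and let $t>0$.
Consider compact sets $F_0\subset\{y\in B:u(y)\le m\}$ and
$F_1\subset\{y\in B:u(y)\ge m+t\}$ with $|F_0|\ge\frac14|B|$.
If $\rho$ is admissible for $\Ga(F_0,F_1;B)$ and $y\in F_1$, then
$\int_{[y,z]}\rho\,ds\ge1$ for all $z\in F_0\subset B(y,2r)$.
Thus $1\le CrM\rho(y)$, by \eqref{eq-segments}, and the maximal theorem gives
$|F_1|\le Cr^p\int_{\R^n}\rho^p\,dx$.
Together with \ref{m-comp} and \eqref{eq-mod-upper}, used with $K=B$ and
$\Om=B\cap X$, this yields
\[
   |F_1|\le Cr^p\Mod_p(\Ga(F_0,F_1;B)\cap\Ga_E)
   \le\frac{Cr^p}{t^p}\int_{B\cap X}|\nabla u|^p\,dx.
\]
Taking the supremum over $F_1$, and arguing in the same way for $-u$, we get
\[
   \frac{|\{y\in B:|u(y)-m|\ge t\}|}{|B|}
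   \le\min\biggl\{1,\frac{Cr^p}{t^p|B|}
       \int_{B\cap X}|\nabla u|^p\,dx\biggr\}.
\]
As $p>1$, integrating over $t$ proves \ref{m-PI} with $\la=1$.

\ref{m-PI} \imp\ \ref{m-rem}
We use discrete convolutions as in the proof of \cite[Theorem~4.1]{BB}.
Let $u:\R^n\to\R$ be continuous with $u\in\Wp(X)$.
For $\eps>0$, let $B_i$ be the balls of radius $\eps$ centred at the points of
a maximal $\eps$-separated set in $\R^n$.
Let $\{\phi_i\}_i$ be a partition of unity consisting of $C/\eps$-Lipschitz
functions $\phi_i$ vanishing outside $2B_i$, and put
$u_\eps=\sum_iu_{B_i}\phi_i$.
If $2B_j$ meets $B_i$, then $B_j\subset4B_i$.
Hence, a.e.\ in $B_i$,
\[
   |\nabla u_\eps|\le\frac C\eps\fint_{4B_i}|u-u_{4B_i}|\,dx
   \le C\biggl(\frac1{|B_i|}\int_{4\la B_i\cap X}|\nabla u|^p\,dx\biggr)^{1/p}.
\]
The balls $4\la B_i$ have bounded overlap, and so
$\|\nabla u_\eps\|_{L^p(\R^n)}\le C\|\nabla u\|_{L^p(X)}$.
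Since $u_\eps\to u$ locally uniformly, it follows that $u\in\Wploc(\R^n)$ and
$\|\nabla u\|_{L^p(\R^n)}\le C\|\nabla u\|_{L^p(X)}$.
In particular \eqref{eq-closed-graph} holds.
Thus $|E|=0$ and $u\in\Wp(\R^n)$.

\ref{m-ring} \imp\ \ref{m-rem}
Let $U=\{x:r<|x-a|<R\}$.
Let $w$ be the continuous function which is $0$ on $F_0$, is $1$ outside
$B(a,R)$, and is radial and $p$-harmonic in $U$.
It is classical that $\Mod_p\Ga(F_0,F_1;\R^n)=\int_U|\nabla w|^p\,dx$, and
that in $U$ the field $|\nabla w|^{p-2}\nabla w$ is a positive multiple of the
divergence-free field
\[
   \sigma_a(x)=\frac{x-a}{|x-a|^n}.
\]
If $v\in\Wp(X)$ is continuous on $\R^n$ and has compact support in $U$, then
\ref{m-ring} and \eqref{eq-mod-upper}, with $K=\R^n$ and $\Om=X$, give
\[
   \int_U|\nabla w|^p\,dx\le\int_{U\cap X}|\nabla w+t\nabla v|^p\,dx
   \quad\text{for all }t\in\R.
\]
Taking $t=0$ shows that $|U\cap E|=0$ for all such rings, so that $|E|=0$.
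The right-hand side therefore has a minimum at $t=0$, and hence
$\int_X\sigma_a\cdot\nabla v\,dx=0$.

Now let $u:\R^n\to\R$ be continuous with $u\in\Wp(X)$.
Choosing $v=\eta u$, with $r$ small and $R$ large, we obtain
\begin{equation}\label{eq-first-var}
   \int_{\R^n}u\,\sigma_a\cdot\nabla\eta\,dx
   =-\int_X\eta\,\sigma_a\cdot\nabla u\,dx
   \quad\text{for }\eta\in C_c^\infty(\R^n\setm\{a\}).
\end{equation}
Fix $x_0\in\R^n$ and $1\le k\le n$, and let $a_i=x_0+e_i$, $i=1,\ldots,n$.
In a small ball around $x_0$ we can write $e_k=\sum_ib_i\sigma_{a_i}$ with
smooth coefficients $b_i$.
For test functions $\eta$ supported in this ball,
$\partial_k\eta=\sum_i\sigma_{a_i}\cdot\nabla(\eta b_i)$.
So \eqref{eq-first-var} gives
$\int_{\R^n}u\,\partial_k\eta\,dx=-\int_X\eta\,\partial_ku\,dx$.
Thus $u\in\Wp(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-CNED}]
For $p=n$, the CNED condition follows from
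Theorem~\ref{thm-main}\,\ref{m-mod} and implies
Theorem~\ref{thm-main}\,\ref{m-ring}.
\end{proof}

In the plane, Theorem~\ref{thm-main} gives a purely topological obstruction to
removability.

\begin{cor}
Assume that $E\subset\R^2$ is $p$-removable for some $1<p<\infty$.
Then every point has arbitrarily small open neighbourhoods whose boundaries
meet $E$ in countable sets.
In particular, $E$ does not contain uncountably many pairwise disjoint
nondegenerate continua.
\end{cor}

\begin{proof}
We may assume that the point is $0$.
Let $s>0$ and $G=(-3s,3s)\times(s,2s)$.
Take closed discs $F_0,F_1\subset G$ lying in $\{x:x_1<-2s\}$ and
$\{x:x_1>2s\}$, respectively.
As $\Mod_p\Ga(F_0,F_1;G)>0$, some curve in $\Ga_E$ joins them within $G$, by
\eqref{eq-mod-equal}.
Do the same in the three rectangles obtained by rotating $G$ around $0$
through multiples of $\pi/2$.
The four curves cross in the corner squares, and their union separates $0$
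from $\infty$.
The component of its complement containing $0$ is the desired neighbourhood.

Finally, choose a countable base consisting of such neighbourhoods.
Their boundaries contain only countably many points of $E$, and every
nondegenerate continuum in $E$ contains one of these points.
\end{proof}

\section{Continuous holomorphic functions}\label{sect-hol}

\emph{In this section, $n=p=2$ and $E\subset\C$ is compact.}

\medskip

For $\psi\in L^2(\C)$ with compact support, let
\[
   \mathcal C\psi(z)=\frac1\pi\int_\C\frac{\psi(w)}{z-w}\,dA(w).
\]
Recall that $\mathcal C\psi\in W^{1,2}_{\rm loc}(\C)$,
$\nabla\mathcal C\psi\in L^2(\C)$ and $\dbar\mathcal C\psi=\psi$, and that
$\mathcal C\dbar\phi=\phi$ a.e.\ for compactly supported $\phi\in W^{1,2}(\C)$,
see Astala--Iwaniec--Martin~\cite[Chapter~4]{AIM}.

If $u\in W^{1,2}(X)$ is continuous on $\C$ and has compact support, then
subtracting $\mathcal C(\chi_X\dbar u)$ from $u$ produces a function which is
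holomorphic in $X$, but which need not be continuous on $\C$.
We restore the continuity by using the localization operator of
Vitushkin~\cite{Vit}, with a nonsmooth cutoff function which is small where a
suitable potential is large.
The majorant $h$ below is obtained by an iteration which is familiar from
the theory of Hardy spaces, cf.\ Kislyakov~\cite{Kis}.

\begin{proof}[Proof of Theorem~\ref{thm-hol}]
By Theorem~\ref{thm-CNED}, we may replace ``CNED'' by ``$2$-removable''.
If $E$ is $2$-removable, then $|E|=0$ and every $F$ as in the statement belongs
to $W^{1,2}_{\rm loc}(\C)$.
By Weyl's lemma, $F$ is entire, and being bounded it is constant.

Conversely, assume that all such $F$ are constant.
Let $u:\C\to\R$ be continuous with $u\in W^{1,2}(X)$.
We shall show that $u\in W^{1,2}(\C)$, and may assume that $u$ has compact
support, since $E$ is compact.
Let $f=\dbar u$ in $X$ and $f=0$ on $E$.

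Choose an increasing function $\theta:[0,\infty)\to[1,\infty)$, tending to
$\infty$, such that $h_0:=|f|\theta(|f|)\in L^2(\C)$.
Let $G_1(z)=e^{-|z|}/(2\pi|z|)$ be the Bessel kernel of order one.
For $b\in L^2(\C)$ we have $G_1*b\in W^{1,2}(\C)$ and
$\|\nabla(G_1*b)\|_{L^2}\le\|b\|_{L^2}$.
Put
\[
   h_{k+1}=|\nabla(G_1*h_k)|,\qquad h=\sum_{k=0}^\infty2^{-k}h_k
   \quad\text{and}\quad V=G_1*h.
\]
Then $h\in L^2(\C)$, and $V:\C\to[0,\infty]$ is lower semicontinuous and
belongs to $W^{1,2}(\C)$.
Moreover, a.e.\ in $\C$,
\begin{equation}\label{eq-h}
   |\nabla V|\le2h\quad\text{and}\quad
   |f|\le t+\frac{h}{\theta(t)}\quad\text{for all }t>0.
\end{equation}
Take a disc $B$ and $\eta\in C_c^\infty(B)$ such that $0\le\eta\le1$ and
$\eta=1$ near $\supp u$.
For $\eps>0$, let $\phi=\eta e^{-\eps V}\in W^{1,2}(\C)$.
We claim that
\begin{equation}\label{eq-N}
   N:=\sup_{z\in\C}\int_\C\frac{|\nabla\phi|+h\phi}{|z-w|}\,dA(w)<\infty.
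\end{equation}
To see this, consider the compact sets $A_k=\{w\in\overline B:V(w)\le k\}$,
$k\ge1$.
If $A_k\ne\varnothing$ and $z'\in A_k$ is a point closest to $z$, then
$|z'-w|\le2|z-w|$ for $w\in A_k$, and so
\[
   \int_{A_k}\frac{h(w)}{|z-w|}\,dA(w)
   \le2\int_{A_k}\frac{h(w)}{|z'-w|}\,dA(w)\le CV(z')\le Ck,
\]
where $C$ only depends on $B$.
As $e^{-\eps V}\le\sum_{k\ge1}e^{-\eps(k-1)}\chi_{A_k}$ in $B$ and
$|\nabla\phi|\le|\nabla\eta|+2\eps h\phi$, this proves \eqref{eq-N}.

Now define
\[
   F(z)=\frac1\pi\int_\C
   \frac{(u(z)-u(w))\dbar\phi(w)-f(w)\phi(w)}{z-w}\,dA(w).
\]
Let $\omega$ be the modulus of continuity of $u$.
By \eqref{eq-h} and \eqref{eq-N}, the integral over $B(z,\de)$ of the absolute
value of the integrand is at most
\[
   N\omega(\de)+2\pi t\de+\frac N{\theta(t)}\quad\text{for every }t>0.
\]
It thus tends to $0$ as $\de\to0$, uniformly in $z$.
Hence $F$ is the uniform limit of the functions obtained by replacing
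$1/(z-w)$ with $(\bar z-\bar w)/\max\{|z-w|,\de\}^2$.
These are continuous and vanish at $\infty$, and so the same holds for $F$.

Since $\mathcal C\dbar\phi=\phi$ a.e., we have
\[
   F=u\phi-\mathcal C\psi\quad\text{a.e.},
   \quad\text{where }\psi=u\,\dbar\phi+f\phi\in L^2(\C).
\]
The product rule shows that $u\phi\in W^{1,2}(X)$ and $\dbar(u\phi)=\psi$ in
$X$.
Thus $F$ is holomorphic in $X$ and $F'\in L^2(X)$.
By our assumption, $F\equiv0$, i.e.\ $u\phi=\mathcal C\psi$ a.e.

Finally, let $\eps\to0$.
On $\supp u$ we have $\phi\to1$ boundedly a.e.\ and $|\nabla\phi|\le2\eps h$.
Hence $u\phi\to u$ and $\psi\to f$ in $L^2(\C)$, with supports in $B$.
It follows that $u=\mathcal Cf$ a.e., and so $u\in W^{1,2}(\C)$.

The last statement is a special case, since $E$ has zero continuous analytic
capacity exactly when all continuous functions on $\C\cup\{\infty\}$ which are
holomorphic outside $E$ are constant.
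\end{proof}

Ahlfors--Beurling~\cite{AB} also showed that if the complement of $E$ carries
a nonconstant holomorphic function with finite Dirichlet integral, then it
carries a univalent function which is not a M\"obius transformation.
By Theorem~\ref{thm-hol}, what remains of Ntalampekos's conjecture for compact
planar sets is the continuous counterpart of this step.
It is equivalent to the question of Jones~\cite{Jones} and
Jones--Smirnov~\cite{JS} whether conformally removable sets are $2$-removable.

\begin{openprob}
Assume that there is a nonconstant continuous function on $\C\cup\{\infty\}$
which is holomorphic outside $E$ and has finite Dirichlet integral there.
Is there then a homeomorphism of $\C\cup\{\infty\}$ which is conformal outside
$E$ and is not a M\"obius transformation?
\end{openprob}

\end{document}
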